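\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{exam}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\fM}{\mathfrak{M}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title[Non-admissibility over rational function fields]
{Non-admissibility over rational function fields of $p$-adic and number fields}
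\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite group $G$ is admissible over a field $F$ if some central division $F$-algebra is a $G$-crossed product. We show that not every finite group is admissible over $\Q(t)$: the group $C_2^{85}$ is not, and neither are the symmetric and alternating groups of large degree. More generally, for a number field $K$, a $K(t)$-admissible group satisfies Schacher's local conditions at the prime $2$ up to an index that depends only on the exponent of its $2$-Sylow subgroup. For two families of $2$-groups, this determines the admissible ranks over every $K(t)$ up to an absolute additive constant.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field and $G$ a finite group. A Galois extension $L/F$ is \emph{$F$-adequate} if $L$ is a maximal subfield of a central division algebra of finite dimension over $F$. The group $G$ is \emph{$F$-admissible} if it is the Galois group of such an extension. These notions are due to Schacher \cite{Sch}, who found that they are very restrictive over a number field $K$. Write $G(p)$ for a $p$-Sylow subgroup of $G$. If $G$ is $K$-admissible, then for every prime $p$ one of the following holds:
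\begin{enumerate}
\item[(i)] $G(p)$ is metacyclic, so that its order is at most the square of its exponent;
\item[(ii)] there are two primes of $K$ above $p$, and over each of the two completions some subgroup of $G$ containing $G(p)$ is a Galois group.
\end{enumerate}

Admissibility over the rational function field $K(t)$ was taken up by Fein, Saltman and Schacher in the early 1990s \cite{FSS1,FSS2}. Here many more groups occur. The following are known to be admissible:
\begin{enumerate}
\item over $K(t)$, all $K$-admissible groups, by extension of scalars;
\item over $\Q(t)$, all abelian groups with at most three generators \cite{FSS2};
\item over $\Q(\mu_n)(t)$, all abelian groups of order $n$ with at most four generators \cite{RS};
\item over $\Q(t)$, all $\Q((t))$-admissible groups of odd order \cite{FS}.
\end{enumerate}

Restrictions are known when the field of constants is complete. Harbater, Hartmann and Krashen \cite{HHK} treated algebraically closed residue fields. Reddy and Suresh \cite{RS} gave the first example of a group that is not admissible over $\Q_p(t)$. Both papers concern groups of order prime to the residue characteristic, and both rely on patching, which is not available over number fields. As far as we know, no finite group has been shown to be non-admissible over $\Q(t)$, or over $K(t)$ for any number field $K$.

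\begin{prob}\label{prob}
Is every finite group $\Q(t)$-admissible? If not, what remains of conditions {\rm (i)} and {\rm (ii)} over $K(t)$?
\end{prob}

In Theorem~\ref{ranks}(2) we use a dimension count with which Neftin and Vishne \cite{NV} studied admissibility under extensions of number fields. They reduce admissibility to realization problems over $p$-adic fields, and solve these by means of the Demushkin relation. The relation is governed by a nondegenerate bilinear form. About half of the generators can be made free, and no more, because an isotropic subspace has at most half the dimension.

Over $K(t)$ there is no local criterion for adequacy. We show that the reduction to local realizability nevertheless survives, provided that one gives up a bounded index. We begin with $p$-adic constants, at the prime excluded in \cite{RS}.

\begin{prop}\label{local}
Let $k$ be a $p$-adic field and $G$ a $k(t)$-admissible group. Let $e$ be the exponent of $G(p)$. Then some subgroup $H\leq G$ with $|H(p)|\geq |G(p)|/e^4$ is realizable over $k$.
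\end{prop}

Our main theorem is the analogue of Schacher's alternative for $p=2$.

\begin{thm}\label{main}
Let $K$ be a number field and $G$ a $K(t)$-admissible group. Let $2^a$ be the exponent of $G(2)$. Then one of the following holds:
\begin{enumerate}
\item[(i)] $|G(2)|\leq 2^{84a^2}$;
\item[(ii)] there are two distinct primes $v_1,v_2$ of $K$ above $2$ and subgroups $G_1,G_2\leq G$ such that $G_i$ is realizable over $K_{v_i}$ and $|G_i(2)|\geq |G(2)|/2^{82a^2}$, for $i=1,2$.
\end{enumerate}
\end{thm}

In particular, the first question in Problem~\ref{prob} has a negative answer:

\begin{cor}\label{corQ}
Let $K=\Q$, or let $K$ be any number field with a single prime above $2$. Then $C_2^r$ is not $K(t)$-admissible for $r\geq 85$, and $S_n$ and $A_n$ are not $K(t)$-admissible for $n\geq 2^{15}$.
\end{cor}

When $2$ decomposes in $K$, the local degrees take over. Let $W_r$ be the free group of rank $r$ in the variety defined by the laws $x^4=[x^2,y]=1$. It is a central extension of $C_2^r$, of order $2^{r(r+3)/2}$.

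\begin{thm}\label{ranks}
Let $K$ be a number field with at least two primes above $2$. List the degrees $[K_v:\Q_2]$, $v\mid 2$, in non-increasing order, and let $n$ be the second one.
\begin{enumerate}
\item $C_2^r$ is $K(t)$-admissible if $r\leq n+2$, and is not if $r>n+84$.
\item $W_r$ is $K(t)$-admissible if $r\leq n/2+1$, and is not if $r>n/2+329$.
\end{enumerate}
\end{thm}

Thus the halving phenomenon of \cite{NV} is visible over $K(t)$. We also obtain:

\begin{cor}\label{finite}
For every number field $K$ and every $a$, only finitely many groups of exponent $2^a$ are $K(t)$-admissible.
\end{cor}

The proof of Theorem~\ref{main} requires a bound on the index of a $2$-primary Brauer class over $K(t)$ in terms of its period. Lieblich, Parimala and Suresh \cite{LPS} derived bounds of this kind from a conjecture of Colliot-Th\'el\`ene. For lack of a published unconditional reference, we prove the crude estimate that we need in the Appendix, by the circle method. It serves only as a tool. Our constants are not meant to be optimal, and we do not classify the $K(t)$-admissible groups. Over number fields we treat only the prime $2$ (see Remark~\ref{odd}).

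Section~\ref{sec:pre} collects the background. Section~\ref{sec:2gp} solves the realization problems for $C_2^r$ and $W_r$. The reduction to the field of constants is carried out in Section~\ref{sec:spec} and applied to number fields in Section~\ref{sec:nf}.

\section{Preliminaries}\label{sec:pre}

\subsection{Admissibility and the index}
For a finite extension $L/F$, let $\Br(L/F)$ be the group of Brauer classes of $F$ split by $L$. A $G$-extension $L/F$ is adequate if and only if $\Br(L/F)$ contains a class of index $|G|$. The $p$-primary part of such a class has index $|G(p)|$. Recall that $\ind(\alpha+\beta)$ divides $\ind(\alpha)\ind(\beta)$, and that $\ind(\alpha)$ divides $[F':F]\ind(\alpha_{F'})$ for a finite extension $F'/F$.

Over a number field, the index of a class is the least common multiple of the orders of its local invariants, and these invariants add up to zero. Hence a nonzero $p$-primary class attains its index at two or more places. In the other direction we use the following case of Schacher's criterion.

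\begin{thm}[Schacher, \cite{Sch}]\label{schacher}
Let $L/K$ be a Galois extension of number fields whose group $G$ is a $p$-group. If two distinct primes of $K$ have decomposition group $G$, then $L$ is $K$-adequate.
\end{thm}

\subsection{Residues}\label{ss:res}
Let $K$ be a field of characteristic $0$. At each place $w$ of $K(t)$ that is trivial on $K$, a class $\alpha\in\Br(K(t))$ has a residue $\partial_w\alpha$. This is a character of the absolute Galois group of the residue field. The following facts are standard (see \cite[Chapter 6]{GS} and \cite[Chapter 10]{Sal}).
\begin{enumerate}
\item[(R1)] Almost all residues of $\alpha$ vanish. If all of them vanish, then $\alpha$ comes from $\Br(K)$.
\item[(R2)] Let $w'$ be a place above $w$ in a finite extension $L$, with ramification index $\epsilon$. Then $\partial_{w'}\alpha_L$ is the restriction of $\epsilon\,\partial_w\alpha$.
\item[(R3)] The map $\Br(K)\to\Br(K((t-c)))$ is injective for $c\in K$. If $\alpha$ has zero residue at $t=c$, then over $K((t-c))$ it agrees with a class $\alpha(c)\in\Br(K)$.
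\end{enumerate}

\subsection{Period and index}
We use two results on $p$-adic function fields. Both hold for all $p$, including $p=2$.

\begin{thm}\label{padic}
Let $k$ be a $p$-adic field.
\begin{enumerate}
\item {\rm (Parimala--Suresh, \cite{PS})} The index of a $p$-primary class in $\Br(k(t))$ divides the square of its period.
\item {\rm (Leep, \cite{Leep})} Every quadratic form of dimension $9$ over $k(t)$ is isotropic.
\end{enumerate}
\end{thm}

For number fields, the Appendix provides the following substitute.

\begin{prop}\label{iso}
Let $K$ be a totally imaginary number field. Every quadratic form of dimension $58$ over $K(t)$ is isotropic.
\end{prop}

\subsection{Galois groups of local fields}\label{ss:loc}
Let $k$ be a $p$-adic field of degree $n$ over $\Q_p$. The Galois group of its maximal $p$-extension is free of rank $n+1$ if $\mu_p\not\subset k$, and is a Demushkin group of rank $n+2$ otherwise \cite[II.5.6]{Ser}. For $p=2$, the bilinear form attached to the Demushkin relation is the Hilbert symbol. It is a nondegenerate symmetric form on the space $k^\times/k^{\times2}$, of dimension $n+2$ over $\F_2$.

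For a prime $\ell\neq p$, every $\ell$-extension of $k$ is tamely ramified. Hence the $\ell$-Sylow subgroups of a finite Galois group over $k$ are metacyclic.

\section{$2$-groups}\label{sec:2gp}

\subsection{Realizability over $2$-adic fields}
The first lemma is well known; see for example \cite{MS}.

\begin{lem}\label{embed}
Let $E$ be a field of characteristic not $2$. Then $W_r$ is realizable over $E$ if and only if there are independent square classes $b_1,\dots,b_r$ with $(b_i,b_j)=0$ in $\Br(E)$ for all $i\leq j$. Given such classes, there is a $W_r$-extension in which the Frattini subgroup has fixed field $E(\sqrt{b_1},\dots,\sqrt{b_r})$.
\end{lem}

\begin{proof}
Let $x_1,\dots,x_r$ be free generators of $W_r$. The Frattini subgroup is central and elementary abelian, with basis $x_i^2$ and $[x_i,x_j]$ for $i<j$. In this basis, the class of $W_r$ as an extension of $C_2^r$ has coordinates $\chi_i\cup\chi_j$, $i\leq j$, where the $\chi_i$ are the coordinate characters. So the epimorphism from the absolute Galois group to $C_2^r$ given by $b_1,\dots,b_r$ lifts to $W_r$ exactly when all $(b_i,b_j)$ vanish. Every lift is onto, since it is onto modulo the Frattini subgroup.
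\end{proof}

The next lemma is the dimension count of \cite[Section 3]{NV}, in the form that we need.

\begin{lem}\label{half}
Let $k$ be a $2$-adic field of degree $n$. Then $C_2^r$ is realizable over $k$ if and only if $r\leq n+2$, and $W_r$ is realizable over $k$ if and only if $r\leq n/2+1$.
\end{lem}

\begin{proof}
The first statement is Kummer theory. By Lemma~\ref{embed}, the second asks for a subspace $U\subseteq k^\times/k^{\times2}$ of dimension $r$ with $U\subseteq U^\perp$. If $U$ exists, then $2r\leq n+2$ by nondegeneracy.

Conversely, the map $b\mapsto(b,b)$ is linear. So the Hilbert symbol is alternating on a subspace of dimension at least $n+1$. That subspace contains a totally isotropic one of dimension $\lceil (n+1)/2\rceil=\lfloor n/2\rfloor+1$.
\end{proof}

\subsection{Admissibility over number fields}

\begin{prop}\label{exist}
Let $K$ be a number field with distinct primes $v_1,v_2$ above $2$, both of local degree at least $n$. Then $C_2^r$ is $K$-admissible for $r\leq n+2$, and $W_r$ is $K$-admissible for $r\leq n/2+1$.
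\end{prop}

\begin{proof}
For $C_2^r$, use weak approximation to choose $r$ elements of $K^\times$ that are independent modulo squares in both completions. Then apply Theorem~\ref{schacher}.

For $W_r$, Lemmas~\ref{embed} and~\ref{half} give $r$ independent square classes spanning a totally isotropic subspace in each of $K_{v_1}$ and $K_{v_2}$. We construct $b_1,\dots,b_r\in K^\times$ and primes $\mathfrak q_1,\dots,\mathfrak q_r$ inductively. Let $S_j$ consist of the archimedean places, the primes above $2$, and $\mathfrak q_1,\dots,\mathfrak q_{j-1}$. By weak approximation and Dirichlet's theorem for ray classes, there is an element $b_j$ such that:
\begin{enumerate}
\item $b_j$ lies in the $j$-th chosen square class at $v_1$ and at $v_2$;
\item $b_j$ is a square at the other places of $S_j$;
\item $b_j$ is a unit at all primes outside $S_j$, except for one prime $\mathfrak q_j$.
\end{enumerate}
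Let $i\leq j$. The class $(b_i,b_j)$ is trivial at the places of $S_j$, by (1) and (2). It is trivial outside $S_j\cup\{\mathfrak q_j\}$, where both entries are units. By reciprocity it is trivial everywhere, and hence is zero.

Lemma~\ref{embed} now gives a $W_r$-extension of $K$. Its decomposition groups at $v_1$ and $v_2$ map onto the Frattini quotient, so they equal $W_r$. Theorem~\ref{schacher} applies.
\end{proof}

\section{Reduction to the field of constants}\label{sec:spec}

\subsection{Specialization}
Specializations of Brauer classes of $K(t)$ were used to detect the period in \cite{FSS1}. We need a version that keeps track of the index.

\begin{prop}\label{spec}
Let $K$ be a field of characteristic $0$ and $G$ a $K(t)$-admissible group. Let $p$ be a prime and $e$ the exponent of $G(p)$. Then there are a Galois extension $l/K$, whose group embeds in $G$, and $p$-primary classes $\alpha_0\in\Br(l/K)$ and $\alpha_1\in\Br(K(t))$, such that
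$$e^2\alpha_1=0\qquad\text{and}\qquad |G(p)|\ \text{ divides }\ \ind(\alpha_0)\ind(\alpha_1).$$
\end{prop}

\begin{proof}
Let $L/K(t)$ be an adequate $G$-extension. Choose a $p$-primary class $\alpha$ of index $|G(p)|$ that is split by $L$.

Let $w$ be a place of $K(t)$ trivial on $K$, with decomposition and inertia groups $D\supseteq I$ in $G$. The residue characteristic is $0$, so $I$ is cyclic. Thus the $p$-part of $|I|$ divides $e$. By (R2), the character $|I|\,\partial_w\alpha$ factors through $D/I$. Its order is a power of $p$, and therefore divides $e$. Since $\partial_w\alpha$ itself has $p$-power order, $e^2\partial_w\alpha=0$. By (R1), the class $e^2\alpha$ comes from $\Br(K)$.

Choose $c\in K$ such that $L$ is unramified and $\alpha$ has zero residue at $t=c$. A completion of $L$ above this place has the form $l((t-c))$, where $l/K$ is Galois and its group embeds in $G$. Put $\alpha_0=\alpha(c)$ and $\alpha_1=\alpha-\alpha_0$.

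Since $l((t-c))$ splits $\alpha$, the field $l$ splits $\alpha_0$, by (R3) over $l$. The class $e^2\alpha_1$ comes from $\Br(K)$ and vanishes over $K((t-c))$, so it is zero. Finally, $\ind(\alpha)$ divides $\ind(\alpha_0)\ind(\alpha_1)$.
\end{proof}

\subsection{$p$-adic constants}

\begin{proof}[Proof of Proposition~\ref{local}]
Apply Proposition~\ref{spec} over $k$ and put $H=\Gal(l/k)$. Then $\ind(\alpha_0)$ divides $|H(p)|$. By Theorem~\ref{padic}(1), $\ind(\alpha_1)$ divides $e^4$.
\end{proof}

\begin{exam}
Let $k$ be a $p$-adic field of degree $n$. Then $C_p^r$ is $k(t)$-admissible for $r\leq n+1$, and is not for $r>n+6$.
\end{exam}

\begin{proof}
For $r\leq n+1$ the group is realizable over $k$, and every finite Galois extension of $k$ is adequate. Conversely, if $C_p^r$ is $k(t)$-admissible, then a subgroup of rank at least $r-4$ is realizable over $k$. By Subsection~\ref{ss:loc}, $r-4\leq n+2$.
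\end{proof}

\section{Function fields over number fields}\label{sec:nf}

\subsection{Main Theorem}
We first turn Proposition~\ref{iso} into a bound on the index. The passage through symbol length is standard; compare \cite{Mat}.

\begin{lem}\label{index}
Let $K$ be a number field and $a\geq1$. If $\alpha\in\Br(K(t))$ is killed by $2^{2a}$, then $\ind(\alpha)\leq 2^{82a^2}$.
\end{lem}

\begin{proof}
Put $m=2a$ and $F=K(\mu_{2^m})(t)$. The field of constants of $F$ is totally imaginary, and $[F:K(t)]$ divides $2^{m-1}$.

By Merkurjev's theorem, each $2$-torsion class in $\Br(F)$ is the Clifford invariant of an anisotropic form of even dimension and trivial discriminant. By Proposition~\ref{iso}, this form has dimension at most $56$. So the class is a sum of at most $27$ quaternion classes \cite[Chapter V]{Lam}.

By the Merkurjev--Suslin theorem \cite[Chapter 8]{GS}, the norm residue map identifies $K_2(F)/2^j$ with the $2^j$-torsion of $\Br(F)$, for $j\leq m$. Thus every element of $K_2(F)$ is congruent modulo $2K_2(F)$ to a sum of $27$ symbols. Iterating, $\alpha_F$ is the image of an element $\sum_{j=0}^{m-1}2^j\sigma_j$, where each $\sigma_j$ is a sum of $27$ symbols.

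The image of $2^j\{x,y\}$ is the class of a symbol algebra of degree $2^{m-j}$. Hence
$$\log_2\ind(\alpha)\leq m-1+27\,\frac{m(m+1)}2=54a^2+29a-1\leq 82a^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume $a\geq 1$. Let $l$ and $\alpha_0$ be given by Proposition~\ref{spec} for $p=2$. By Lemma~\ref{index},
\begin{equation}\label{lower}
\ind(\alpha_0)\geq |G(2)|/2^{82a^2}.
\end{equation}
If $\ind(\alpha_0)\leq 2^{2a}$, then (i) holds.

Suppose that $\ind(\alpha_0)>2^{2a}$. Let $v_1,v_2$ be two places of $K$ at which $\alpha_0$ attains its index. Let $G_i\leq G$ be a decomposition group of $l/K$ at $v_i$. It is realizable over $K_{v_i}$. Since $l$ splits $\alpha_0$, the index of $\alpha_0$ divides $|G_i(2)|$.

If $v_i$ were archimedean or of odd residue characteristic, then $G_i(2)$ would be metacyclic, of order at most $2^{2a}$. So both places lie above $2$, and \eqref{lower} gives (ii).
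\end{proof}

\begin{rem}\label{odd}
The assumption $p=2$ enters only through Lemma~\ref{index}. For an odd prime $p$, any bound on the index of $p$-primary classes over $K(t)$ in terms of their period yields the same alternative, with other constants. We do not prove such a bound here.
\end{rem}

\subsection{Wild admissibility}

\begin{proof}[Proof of Theorem~\ref{ranks}]
The positive statements follow from Proposition~\ref{exist} by extension of scalars. For the negative ones, note that among any two primes above $2$, one has local degree at most $n$.

(1) Suppose that $C_2^r$ is $K(t)$-admissible, and apply Theorem~\ref{main} with $a=1$. In case (i), $r\leq84$. In case (ii), Lemma~\ref{half} gives $r-82\leq n+2$.

(2) Suppose that $W_r$ is $K(t)$-admissible. Now $a=2$. In case (i), $r(r+3)/2\leq336$, so $r\leq24$. In case (ii), a subgroup $H\leq W_r$ of index at most $2^{328}$ is realizable over a $2$-adic field of degree at most $n$.

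The image of $H$ in $C_2^r$ has dimension $s\geq r-328$. Choose $h_1,\dots,h_s\in H$ with independent images, and extend them to a set of $r$ generators of $W_r$. Since $W_r$ is finite and relatively free, these are free generators. Sending the last $r-s$ of them to $1$ maps $H$ onto $W_s$. By Lemma~\ref{half}, $s\leq n/2+1$, so $r\leq n/2+329$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{finite}]
Let $G$ be $K(t)$-admissible of exponent $2^a$. By Theorem~\ref{main} and Subsection~\ref{ss:loc}, it has a subgroup of index at most $2^{84a^2}$ that is generated by $[K:\Q]+2$ elements. Zelmanov's solution of the restricted Burnside problem \cite{Zel} bounds the order of this subgroup in terms of $a$ and $[K:\Q]$.
\end{proof}

\subsection{Examples}

\begin{proof}[Proof of Corollary~\ref{corQ}]
Case (ii) of Theorem~\ref{main} cannot occur. So a $K(t)$-admissible group satisfies $|G(2)|\leq2^{84a^2}$, which excludes $C_2^r$ for $r\geq85$.

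Let $2^b\leq n<2^{b+1}$. A $2$-Sylow subgroup of $S_n$ or $A_n$ has exponent at most $2^b$ and order at least $2^{2^b-2}$. For $b\geq15$ we have $2^b-2>84b^2$.
\end{proof}

\begin{exam}
The simple groups $\operatorname{SL}_2(2^f)$ with $f\geq85$ are not $\Q(t)$-admissible, since their $2$-Sylow subgroups are elementary abelian of rank $f$.
\end{exam}

\begin{exam}
Let $K$ have exactly two primes above $2$, both of degree $n>658$. By Theorem~\ref{ranks}, $C_2^n$ is $K(t)$-admissible and $W_n$ is not. So the number of generators of a $2$-group is not the only obstruction.
\end{exam}

\appendix
\section{Isotropy over $K(t)$}

We prove Proposition~\ref{iso}. As in the method of Tsen and Lang, we look for a polynomial zero of large degree and compare coefficients. The resulting system is solved by the circle method. Steps 4 and 5 follow the classical pattern of Birch \cite{Bir}. The point is the mean value estimate of Step 3, in which the number of variables does not depend on the degree.

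Let $\cO$ be the ring of integers of $K$ and $\kappa=[K:\Q]$. For a ring $A$, let $A[t]_D$ denote the polynomials of degree at most $D$, with $A[t]_{-1}=0$. Let $q$ be a form of dimension $58$ over $K(t)$. We may assume that $q$ is nondegenerate.

\subsection*{Step 1. Coprime coefficients}
We claim that $q$ has a subform $\langle a_1,\dots,a_{50}\rangle$ in which the $a_i\in\cO[t]$ have even degrees $2\delta_i$, and $a_1\cdots a_{50}$ is squarefree in $K[t]$.

Suppose that $a_1,\dots,a_{j-1}$ have been found, with $j\leq 50$. Their orthogonal complement $q'$ has dimension at least $9$. Let $\Sigma$ consist of the place $t=\infty$ and the places dividing $a_1\cdots a_{j-1}$. The residue fields at these places are totally imaginary number fields. By the theorems of Hasse--Minkowski and Springer, $q'$ is isotropic over each completion of $K(t)$ at $\Sigma$, and so represents $1$ there.

By weak approximation, $q'$ represents an element of $K(t)$ that is a unit at every place of $\Sigma$. Multiply it by a square to obtain a squarefree polynomial $a_j\in\cO[t]$. It has even valuation at every place of $\Sigma$, which proves the claim.

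For a large integer $d$, put $d_i=d-\delta_i$ and consider
$$f\colon X=\bigoplus_{i=1}^{50}\cO[t]_{d_i}\longrightarrow Y=\cO[t]_{2d},\qquad f(x)=\sum_i a_ix_i^2 .$$
The lattice $Y$ has rank $R=\kappa(2d+1)$ over $\Z$. We take $d$ so large that $d\geq 2\max_i\delta_i$ and that the rank $N$ of $X$ exceeds $2R$. It suffices to find a nonzero $x\in X$ with $f(x)=0$.

\subsection*{Step 2. Nonsingular local zeros}
We claim that if $d$ is large enough, then over every completion of $K$ the map $f$ has a zero at which its differential is surjective.

Call an odd prime of $K$ \emph{good} if $a_1\cdots a_{50}$ keeps its degree and remains squarefree modulo that prime. Let $k$ be either the residue field at a good prime, or the completion at one of the finitely many other places. By Hensel's lemma, it is enough to prove the claim over these fields $k$.

The form $\langle a_1,\dots,a_9\rangle$ has a nontrivial zero $(z_i)$ in $k[t]^9$. For completions, this follows from Theorem~\ref{padic}(2), or from Tsen's theorem if $k=\mathbb C$. For finite $k$, put $\Delta=\delta_1+\dots+\delta_9$ and take $z_i\in k[t]_{\Delta-\delta_i}$. This gives $2\Delta+1$ quadratic equations in $8\Delta+9$ unknowns, and the Chevalley--Warning theorem applies. So we may choose the $z_i$ without a common factor, and of degree bounded independently of $k$.

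The polynomials $a_iz_i$ have no common factor either. Indeed, suppose that a prime $\pi$ divides all of them, and choose $j$ with $\pi\nmid z_j$. Then $\pi\mid a_j$, so $\pi\mid z_i$ for all $i\neq j$. It follows that $\pi^2\mid a_jz_j^2$, a contradiction.

Let $h=\max_i(\deg z_i+\delta_i)$, attained at $i=j$. For $d$ large, independently of $k$,
\begin{equation}\label{span}
\sum_{i=1}^9 a_iz_i\,k[t]_{d_i}=k[t]_{d+h}.
\end{equation}
The left side is clearly contained in the right. Conversely, write $g\in k[t]_{d+h}$ as $\sum a_iz_ig_i$, with $g_i$ reduced modulo $a_jz_j$ for $i\neq j$. These $g_i$ have bounded degree, so they lie in $k[t]_{d_i}$. Then $a_jz_jg_j\in k[t]_{d+h}$. Since $\deg(a_jz_j)=h+\delta_j$, also $g_j\in k[t]_{d_j}$.

Choose $z'$ and $h'$ in the same way for $\langle a_{10},\dots,a_{18}\rangle$. Then $(t^{d-h}z,z',0)$ is a zero of $f$. By \eqref{span}, the image of the differential there is
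$$t^{d-h}k[t]_{d+h}+k[t]_{d+h'}=k[t]_{2d}.$$
This proves the claim. From now on $d$ is fixed. Implied constants may depend on $K$, $d$ and the $a_i$.

\subsection*{Step 3. A mean value estimate}
Let $B$ be a large integer, and put $\ee(\theta)=\exp(2\pi i\theta)$. Fix a $\Z$-basis of $\cO$. Together with the powers of $t$, it gives a basis of each $\cO[t]_D$.

A \emph{random element} of a lattice with a basis has independent coordinates, each of which is the difference of two independent uniform elements of $\{1,\dots,B\}$. For a random element $x$ and any homomorphism $\ell$ to $\R/\Z$, the mean $\E\,\ee(\ell(x))$ is a squared absolute value, and so is nonnegative.

Let $b$ be a biadditive map to $\R/\Z$, and let $x,y$ be independent random elements. For homomorphisms $\ell,\ell'$ we then have
\begin{equation}\label{shift}
\bigl|\E\,\ee\bigl(b(x,y)+\ell(x)+\ell'(y)\bigr)\bigr|
\leq\E\,\ee\bigl(b(x,y)+\ell'(y)\bigr)\leq\E\,\ee\bigl(b(x,y)\bigr).
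\end{equation}
For the first inequality, average over $y$ first; for the second, average over $x$ first. In particular, $\E\,\ee(b(x,y))$ is nonnegative. It can only increase when some coordinates of $x$ and $y$ are set to zero: condition on those coordinates and apply \eqref{shift}. We call this \emph{monotonicity}.

We also use the following known bound. A nonsingular quadratic form over $K$ in $s\geq5$ variables has $O(B^{\kappa(s-2)})$ zeros in $\cO^s$ with coordinates at most $B$ in absolute value \cite{Ski,FM}. Hence, for independent random elements $\xi_i,\eta_i$ of $\cO$,
\begin{equation}\label{base}
\Prob(\xi_1\eta_1+\xi_2\eta_2+\xi_3\eta_3=0)\ll B^{-2\kappa}.
\end{equation}

Let $\T_D=\Hom(\cO[t]_D,\R/\Z)$, with Haar measure of total mass $1$. For $\gamma\in\T_D$ put
$$\Phi_D(\gamma)=\E\,\ee(\gamma(xy)),$$
where $x$ and $y$ are independent random elements of $\cO[t]_{\lceil D/2\rceil}$ and $\cO[t]_{\lfloor D/2\rfloor}$. Put $\Phi_{-1}=1$.

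\begin{lem}\label{mean}
$\int_{\T_D}\Phi_D^6\ll B^{-2\kappa(D+1)}$.
\end{lem}

\begin{proof}
Write $x=\sum x_\mu t^\mu$ and $y=\sum y_\nu t^\nu$. Identify $\gamma$ with $(\gamma_0,\dots,\gamma_D)$, where $\gamma_j\in\Hom(\cO,\R/\Z)$ is given by $\gamma_j(c)=\gamma(ct^j)$. Put
$$\Psi_j(\gamma)=\E\,\ee\Bigl(\sum_{\mu\geq\lceil j/2\rceil,\ \nu\geq\lfloor j/2\rfloor}\gamma_{\mu+\nu}(x_\mu y_\nu)\Bigr).$$
Then $\Phi_D=\Psi_0\leq\Psi_1$ by monotonicity, and $\Psi_j=1$ for $j>D$. The function $\Psi_j$ depends only on $\gamma_j,\dots,\gamma_D$.

Let $j\leq D$. In $\Psi_j$, the coordinate $\gamma_j$ occurs only in the term $\gamma_j(\xi\eta)$, where $\xi=x_{\lceil j/2\rceil}$ and $\eta=y_{\lfloor j/2\rfloor}$. Conditioning on these two coefficients gives
$$\Psi_j=\E\bigl[\ee(\gamma_j(\xi\eta))\,c(\xi,\eta)\bigr].$$
Here $c(\xi,\eta)$ does not depend on $\gamma_j$, and $|c(\xi,\eta)|\leq\Psi_{j+2}$ by \eqref{shift}. Cube this identity and integrate over $\gamma_j$. Orthogonality and \eqref{base} give
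$$\int\Psi_j^3\,d\gamma_j\ll B^{-2\kappa}\,\Psi_{j+2}^3 .$$
Since $\Psi_{j+1}$ does not depend on $\gamma_j$, the integrals $I_j=\int\Psi_j^3\Psi_{j+1}^3$ satisfy $I_j\ll B^{-2\kappa}I_{j+1}$. Finally, $\int\Phi_D^6\leq I_0$ and $I_{D+1}=1$.
\end{proof}

Let $\T=\T_{2d}=\Hom(Y,\R/\Z)$. For $\psi\in\T$ put $S_i(\psi)=\E\,\ee(\psi(a_ix^2))$, with $x$ random in $\cO[t]_{d_i}$, and put $S=S_1\cdots S_{50}$. For a random $x\in X$ we have
\begin{equation}\label{count}
\Prob(f(x)=0)=\int_\T S .
\end{equation}

Let $\psi_i\in\T_{2d_i}$ be the map $g\mapsto\psi(2a_ig)$. In the definition of $S_i$, write $x=u-u'$ with $u,u'$ independent and uniform in a box. Apply the Cauchy--Schwarz inequality in $u$ and in $u'$, and then monotonicity. This gives
\begin{equation}\label{weyl}
|S_i(\psi)|^4\leq\Phi_{2d_i}(\psi_i)\leq\Phi_D\bigl(\psi_i|_{\cO[t]_D}\bigr)\qquad\text{for }D\leq 2d_i .
\end{equation}

Let $i\neq j$. Since $a_i$ and $a_j$ are coprime, the map
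\begin{equation}\label{isog}
\cO[t]_{2d_i}\oplus\cO[t]_{2\delta_i-1}\longrightarrow Y,\qquad (g,g')\mapsto 2a_ig+2a_jg',
\end{equation}
is injective. Both sides have rank $R$, so its image has finite index. The dual map $\T\to\T_{2d_i}\times\T_{2\delta_i-1}$ is therefore onto and preserves Haar measure. By \eqref{weyl} and Lemma~\ref{mean},
$$\int_\T|S_i|^{24}|S_j|^{24}\ll B^{-2R}.$$
The product $|S_1\cdots S_{48}|$ is at most the sum of the terms $|S_i|^{24}|S_j|^{24}$ with $i\leq24<j\leq48$. Hence
\begin{equation}\label{L1}
\int_\T|S_1\cdots S_{48}|\ll B^{-2R}.
\end{equation}

\subsection*{Step 4. Minor arcs}
Identify $\T$ with $(\R/\Z)^R$. Let $\fM(Q)$ be the set of points $\tau+B^{-2}\beta$, where $\tau\in\T$ has order at most $Q$, and $\beta\in\R^R$ satisfies $|\beta|\leq Q$. We claim that for every $\varepsilon>0$ there is a $Q$ such that $|S_{49}S_{50}|<\varepsilon$ outside $\fM(Q)$, for all large $B$.

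Suppose that $|S_{49}(\psi)S_{50}(\psi)|\geq\varepsilon$. Let $i\in\{49,50\}$, let $u,w$ be basis elements of $\cO[t]_{d_i}$, and put $\theta=\psi(2a_iuw)$. By \eqref{weyl} and monotonicity, $\E\,\ee(\theta xy)\geq\varepsilon^4$ for independent random integers $x,y$.

The mean over $y$ is at most $(2B\|\theta x\|)^{-2}$, where $\|\cdot\|$ is the distance to $\Z$. So $\|\theta x\|\leq\varepsilon^{-2}B^{-1}$ for at least $\varepsilon^4B/2$ integers $x$ with $|x|<B$. For large $B$, Vinogradov's lemma \cite[Lemma 3.2]{GT} then gives a positive integer $m\ll_\varepsilon1$ with $\|m\theta\|\ll_\varepsilon B^{-2}$.

By \eqref{isog}, the elements $2a_iuw$ with $i\in\{49,50\}$ generate a subgroup of finite index in $Y$. Therefore $\psi\in\fM(Q)$ for some $Q$ depending on $\varepsilon$ but not on $B$. This proves the claim. Together with \eqref{L1} it gives
\begin{equation}\label{minor}
\lim_{Q\to\infty}\ \limsup_{B\to\infty}\ B^{2R}\int_{\T\setminus\fM(Q)}|S|=0 .
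\end{equation}

\subsection*{Step 5. Major arcs}
For $\tau\in\T$ of finite order $m$, let $s(\tau)$ be the mean of $\ee(\tau(f(x)))$ over $X/mX$. For $\beta\in\R^R$, let $J(\beta)$ be the mean of $\ee(\beta\cdot f(x))$, where $x\in[-1,1]^N$ has density $\prod_\nu(1-|x_\nu|)$.

Fix $Q$. For large $B$ the pieces of $\fM(Q)$ are disjoint. As $B\to\infty$, the class of a random $x\in X$ modulo $m$ becomes uniform and independent of $x/B$. So $S(\tau+B^{-2}\beta)$ tends to $s(\tau)J(\beta)$, uniformly for $|\beta|\leq Q$. By \eqref{L1},
$$\Bigl(\sum_{\operatorname{ord}\tau\leq Q}|s(\tau)|\Bigr)\int_{|\beta|\leq Q}|J(\beta)|\,d\beta\ll1,$$
uniformly in $Q$. Since $s(0)=J(0)=1$ and $J$ is continuous, both $\mathfrak S=\sum_\tau s(\tau)$ and $\mathfrak J=\int J$ converge absolutely. Now \eqref{count} and \eqref{minor} give
$$\lim_{B\to\infty}B^{2R}\Prob(f(x)=0)=\mathfrak S\,\mathfrak J .$$

By the Chinese remainder theorem, $\mathfrak S$ is the absolutely convergent product, over the rational primes $p$, of the densities
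$$\sigma_p=\lim_{j\to\infty}p^{j(R-N)}\,\#\{x\in X/p^jX: f(x)\in p^jY\}.$$
By Step 2 and scaling, $f$ has a nonsingular zero in $X\otimes\Z_p$. Hence $\sigma_p>0$ for every $p$ by Hensel's lemma, and $\mathfrak S>0$.

Since $J$ is integrable, the distribution of $f(x)$ for real $x$ has a continuous density, whose value at $0$ is $\mathfrak J$. By Step 2 and scaling, $f$ has a nonsingular zero in $(-1,1)^N$. The implicit function theorem then shows that $\mathfrak J>0$.

Thus $\Prob(f(x)=0)\gg B^{-2R}$ for large $B$. On the other hand, $\Prob(x=0)=B^{-N}$, and $N>2R$. So $f$ has a nonzero zero in $X$, and $q$ is isotropic. \qed

\end{document}
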